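# L-systems without an exponent, and L-systems with irrational exponents

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For $L\subseteq\{0,\dots,k-1\}$, let $m(n,k,L)$ be the largest size of a family of $k$-subsets of $[n]$ whose pairwise intersections have sizes in $L$ [DEF]. The pair $(k,L)$ *has exponent* $\alpha$ if $m(n,k,L)=\Theta(n^\alpha)$ as $n\to\infty$. It is a long-standing problem whether every pair has an exponent, and whether an exponent can be irrational (see [FT, T2]).

The best previous results are the following.

- Frankl [Fr] showed that every rational number $\ge1$ is an exponent.
- For $k\le12$ the exponent exists and is rational [FOT, T1].
- Kupavskii and Terekhov [KT] proved that $\lim\log_n m(n,k,L)$ always exists. They conjectured that it equals the value of a rational linear program.
- Shimizu and Tokushige [ST] disproved that formula, and Tokushige [T3] disproved Füredi's conjectured lower bound in terms of rank. Neither exhibits an irrational value, and [ST] records the existence of exponents as open.

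We settle both questions.

**Theorem 1.** There are $k$, $L$ and an integer $T$ such that $m(n,k,L)=n^{T-o(1)}$ and $m(n,k,L)=o(n^T)$. In particular, $(k,L)$ has no exponent.

**Theorem 2.** For every real algebraic number $\gamma$ and every sufficiently large integer $T$, there are $k,L$ with $m(n,k,L)=\Theta(n^{T+\gamma})$.

A *closure system* $\mathcal M$ on $[s]$ is an intersection-closed family containing $[s]$. Its members are *flats*. An *$\mathcal M$-code* is a set of words of length $s$, any two of which agree exactly on a flat. Let $\mathrm{ex}(q,\mathcal M)$ be the largest size of such a code with at most $q$ symbols in each position.

**Theorem 3.** For every closure system $\mathcal M$ and every sufficiently large integer $T$, there are $k,L$ with $m(n,k,L)=\Theta(n^T\,\mathrm{ex}(n,\mathcal M))$.

Our values of $k$ are enormous, and we do not estimate the rate of decay in Theorem 1.

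**Method and credits.** Janzer, Jin, Sudakov and Wu [JJSW] use colour certificates to turn restrictions on intersection sizes into an intersection-closed pattern, losing only a constant factor. They also extract atoms from arithmetic conditions and realise prescribed patterns by linear algebra. Lemma 4 uses the first of these results, and Lemma 5 resembles the second. Theorem 3 shows that intersection sizes alone can simulate any pattern. Polynomial intersection sizes come from [Fr], and separated scales and congruences also appear in [T3].

We then construct suitable closure systems using entropy. The connection between codes and entropy is from [CY, GT, KT]. Conditionally independent copies, and their iteration, are from [ZY, M]. Encoding linear maps by dependencies is in the spirit of von Staudt constructions [KY].

Logarithms are binary.

## 2. Proof of Theorem 3

We use [JJSW, Theorem 1.7] with two petals. Every $k$-uniform family $\mathcal F$ has a subfamily $\mathcal F'$ of size $\Omega_k(|\mathcal F|)$ with the following property. For each $F\in\mathcal F'$, the sets $F\cap F'$, for $F'\in\mathcal F'\setminus\{F\}$, lie in an intersection-closed family $\mathcal I_F$ of proper subsets of $F$, each of which is the intersection of two distinct members of $\mathcal F$.

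Pass to a $k$-partite subfamily and fix the projection of $\mathcal I_F$ by pigeonholing. This gives the following lemma, which also follows from Füredi's theorem [Fu].

**Lemma 4.** There is a closure system $\mathcal N$ on $[k]$, with all proper flats of size in $L$, and an $\mathcal N$-code $\mathcal C\subseteq[n]^k$ of size $\Omega_k(m(n,k,L))$.

Write $\mathrm{cl}$ for closure and $\vee$ for the closure of a union. For flats $P,B$ put $\chi_P(B)=\mathbf 1[P\subseteq B]$. By triangularity, the $\chi_P$ form a $\mathbb Z$-basis of the integer functions on flats. Also $\chi_P\chi_{P'}=\chi_{P\vee P'}$, and for every set $D$,
$$|B\cap D|=\sum_{y\in D}\chi_{\mathrm{cl}(y)}(B).\tag{1}$$

**Lemma 5.** Let $f$ be an integer function on flats, with value at most $r$ on the ground set. Suppose that $|f-\mu|\le2^{-r-2}$ for some nonnegative measure $\mu$. Then $f$ is a sum of functions $\chi_P$, with repetitions allowed.

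*Proof.* The function $f$ is nonnegative and monotone. If $f\neq0$, take a minimal flat $P$ with $f(P)>0$. Then $f(B\cap P)=f(P)\chi_P(B)$. So $f-f(P)\chi_P$ is within $2^{-r-1}$ of the measure $B\mapsto\mu(B\setminus P)$. Induct on $r$. ∎

Splitting the alphabets gives
$$\mathrm{ex}(\lambda q,\mathcal M)=O\big(\lambda^s\,\mathrm{ex}(q,\mathcal M)\big)\qquad(\lambda\ge1).\tag{2}$$
We shall obtain $m(n,k,L)=\Theta(n^T\mathrm{ex}(\sqrt n,\mathcal M))$. This suffices, because splitting each position in two gives a closure system $\mathcal M'$ with $\mathrm{ex}(q,\mathcal M')=\mathrm{ex}(q^2,\mathcal M)$.

Put $d=s+2$ and $t=2dT$. For $A\in\mathcal M$ and $0\le j\le t$, define
$$\sigma(A,j)=W_0\sum_{i\in A}2^{i-1}+2^s\left(W_1j+\sum_{i\in A}W_{i+1}\binom j{i+1}+|A|\binom jd+(s+1)\binom j{2d}\right).$$
Choose $W_{s+1},\dots,W_1,W_0$ in this order, each sufficiently large, with $W_0$ odd. Then $\sigma$ is injective. Let $k=\sigma([s],t)$, and let $L$ consist of the other values of $\sigma$.

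**Lower bound.** Let $x$ range over an $\mathcal M$-code with $q^d$ symbols, and $z$ over $[q]^t$. Form a word with the entries
$$x_i,\qquad z_a,\qquad (x_i,z_I)\ \ (|I|=i+1),\qquad (x_i,z_I)\ \ (|I|=d),\qquad z_I\ \ (|I|=2d),$$
repeated according to the coefficients in $\sigma$. If $x,x'$ agree exactly on $A$ and $z,z'$ agree in $j$ places, the two words agree in $\sigma(A,j)$ places. Hence $m(kq^{2d},k,L)\ge q^t\,\mathrm{ex}(q^d,\mathcal M)$, which suffices by (2).

**Upper bound.** Take $\mathcal N$ and $\mathcal C$ from Lemma 4. Each flat $B$ has a *type* $(A(B),j(B))$, defined by $|B|=\sigma(A(B),j(B))$.

*Step 1: the largest scale.* Lemma 5, with $\mu(B)=|B|/W_0$, gives
$$\sum_{i\in A(B)}2^{i-1}=\sum_u\chi_{P_u}(B),$$
with fewer than $2^s$ terms on the right. Comparing coefficients in (1), for $D=[k]$, modulo $2^s$ shows that each $P_u$ is the closure of a point. Let $G=\bigvee_uP_u$. Then $A(B\cap Q)=A(B)$ for every flat $Q\supseteq G$.

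*Step 2: tags.* Apply Lemma 5 with $\mu(B)=|B\setminus G|/(2^sW_1)$. It writes $j(B)-j(B\cap G)$ as a sum of $t-j(G)$ functions $\chi_{Z_a}$. Pad the list with copies of $G$ to get flats $Z_1,\dots,Z_t$, called *tags*, and put $Z_I=\bigvee_{a\in I}Z_a$. For every flat $Q\supseteq G$,
$$j(B)=j(B\cap Q)+\#\{a:Z_a\subseteq B,\ Z_a\not\subseteq Q\}.\tag{3}$$
In particular $G\vee Z_{[t]}=[k]$.

On flats containing $G$ we have $A(B)=[s]$ and $\binom jr=\sum_{|I|=r}\chi_{G\vee Z_I}$. So for $|I|=2d$, the coefficient of $\chi_{G\vee Z_I}$ in the function $|B|$ is positive. By (1) for this subsystem,
$$G\vee Z_I=\mathrm{cl}(G\cup\{y\})\quad\text{for some point }y.\tag{4}$$

*Step 3: many independent tags.* Put $\rho=2^{s+1}d$. If $G$ and some $t-\rho$ tags generate $[k]$, then $T$ points generate $[k]$ by (4), and $|\mathcal C|\le n^T$. So assume otherwise.

Start with $Q=G$. Suppose $|I|\le2d$ and $Q\vee Z_I$ contains a tag $Z_b\not\subseteq Q$ with $b\notin I$. Then replace $Q$ by $Q\vee Z_I$, and repeat. Each step makes one more tag redundant as a generator, so there are fewer than $\rho$ steps.

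The final $Q$ is generated by $G$ and at most $2d\rho$ tags. By our assumption it contains fewer than $(2d+1)\rho$ tags. Choose a set $J$ of $g=t-(2d+1)\rho$ indices of tags not contained in $Q$. Then $2d\mid g$, and $g/d>s$ for large $T$.

*Step 4: recovering $\mathcal M$.* For $I\subseteq J$ with $|I|\le2d$, put $Q_I=Q\vee Z_I$. By (3) and the choice of $Q$, the flat $B\cap Q_I$ has type
$$\big(A(B),\ j(B\cap Q)+\#\{a\in I:Z_a\subseteq B\}\big).$$
Comparing sizes gives $Q_I\cap Q_{I'}=Q_{I\cap I'}$. Let $D_I=Q_I\setminus\bigcup_{a\in I}Q_{I\setminus\{a\}}$. Inclusion–exclusion gives
$$|B\cap D_I|=\chi_{Z_I}(B)\cdot(\Delta^{|I|}\sigma)\big(A(B),j(B\cap Q)\big),\tag{5}$$
where $\Delta$ is the forward difference in $j$. Thus $Z_I\subseteq\mathrm{cl}(y)$ for every $y\in D_I$. Put $Z=Z_J$. We use (5) three times.

- For $|I|=2d$, the set $D_I$ is nonempty. So $\mathcal C$ has at most $n$ restrictions to $Z_I$, and at most $n^{g/(2d)}$ restrictions to $Z$.
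- For $|I|=i+1$ and $B\supseteq Z$, the ratio $|B\cap D_I|/(2^sW_{i+1})$ is within $1/8$ of $\mathbf 1[i\in A(B)]$. By Lemma 5 there is a flat $E_i\supseteq Z$ such that, for $B\supseteq Z$, we have $i\in A(B)$ if and only if $E_i\subseteq B$.
- For $|I|=d$ and $B\supseteq Z$, we have $2^{-s}|B\cap D_I|\equiv\sum_i\chi_{E_i}(B)\pmod{s+1}$. So each $\chi_{E_i}$ has a nonzero coefficient. By (1), some $y(I,i)\in D_I$ satisfies $\mathrm{cl}(Z\cup\{y(I,i)\})=E_i$.

Note that $\bigvee_iE_i\supseteq G\vee Z$.

*Step 5: counting.* Partition $J$ into $d$-sets $I$. For a restriction $\zeta$ of a codeword to $Z$, let $\deg_I(\zeta)$ count the pairs $(i,\text{symbol at }y(I,i))$ occurring in codewords that agree with $\zeta$ on $Z_I$. Each such symbol determines the restriction to $Z_I$. So these degrees, summed over all restrictions to $Z_I$, total at most $sn$.

Put $D(\zeta)=\min_I\deg_I(\zeta)$. At most $(s\sqrt n\,2^{-h})^{g/d}$ restrictions $\zeta$ have $D(\zeta)\ge2^h\sqrt n$.

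The words extending $\zeta$, read at $y(I,1),\dots,y(I,s)$, form an $\mathcal M$-code, and these symbols determine the restriction to $G\vee Z$. So $\zeta$ has at most $\mathrm{ex}(D(\zeta),\mathcal M)$ extensions to $G\vee Z$. By (2), the number of restrictions to $G\vee Z$ is
$$O\Big(n^{g/(2d)}\,\mathrm{ex}(\sqrt n,\mathcal M)\sum_{h\ge0}2^{h(s-g/d)}\Big),$$
and the series converges. By (4), another $(t-g)/(2d)$ symbols determine the whole word. This proves Theorem 3. ∎

It remains to construct closure systems. The notation of this section is now released.

## 3. From entropy to closure systems

A *dependency system* is a finite set of coordinates with nonnegative integer *capacities* $c_i$, together with *rules* of the form "the coordinates in $A$ determine coordinate $i$". A code at size $q$ obeys the rules and uses at most $q^{c_i}$ symbols in coordinate $i$. After splitting coordinate $i$ into $c_i$ positions, these are exactly the codes of a closure system.

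A *law* is a probability distribution supported on a code.

**Lemma 6.** Consider a dependency system in which a coordinate $*$, of capacity $c$, determines all the others. Let $F$ be an integer combination of entropies of sets of coordinates. For a law at size $q$, put $\delta=c\log q-H(*)\ge0$. There are a closure system $\mathcal M$ and an integer $T$ with the following properties.

(a) For every $q$, some law satisfies $\log\mathrm{ex}(q,\mathcal M)\le T\log q+F-\delta$.

(b) If a law makes $*$ and all sets occurring in $F$ uniform on their supports, then $\log\mathrm{ex}(q,\mathcal M)\ge T\log q+F-\delta-O(1)$.

*Proof.* Write $F=\sum_{A\in\mathcal P}H(A)-\sum_{A\in\mathcal Q}H(A)$, with multisets $\mathcal P,\mathcal Q$. For each $A\in\mathcal P$ add a coordinate $C_A$, determined by $*$, such that $(A,C_A)$ determines $*$. List these $C_A$ and the members of $\mathcal Q$ as $Y_1,\dots,Y_r$.

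Take $|\mathcal P|+1$ copies of this system, and $r$ common coordinates $V_1,\dots,V_r$. For each copy and each $i$, add a coordinate equivalent to the pair $(Y_i,V_i)$. All new capacities are $c$. Put $T=(|\mathcal P|+|\mathcal Q|+1)c$.

For (a), take a uniform word of a largest code, and select the copy that maximises $H(*)$. In that copy, $H(V_i\mid Y_i)\le c\log q-H(Y_i)$ and $H(C_A)\ge H(*)-H(A)$. So the entropy of the word is at most
$$(|\mathcal P|+1)H(*)+\sum_i\big(c\log q-H(Y_i)\big)\le T\log q+F-\delta.$$

For (b), take independent copies, and let $C_A$ number the words within each fibre of $A$. If $Y_i$ takes $n_i$ values, let $V_i$ range freely over $\lfloor q^c/n_i\rfloor$ values. ∎

We also need pointwise entropy. Let $h(A\mid B)$ be the random variable $-\log\Pr(A\mid B)$, evaluated at the sampled values. It is nonnegative, obeys the chain rule, and has mean $H(A\mid B)$. Since $\mathbb E2^\xi\le1$ implies $\mathbb E\xi^+\le2$, we have two facts.

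**(P1)** If, given $B$, the variable $A$ takes at most $2^{g(B)}$ values, then $\mathbb E(h(A\mid B)-g(B))^+\le2$.

**(P2)** We have $\mathbb E(h(A\mid B,C)-h(A\mid B))^+\le2$. Consequently $\mathbb E|h(A\mid B,C)-h(A\mid B)|\le I(A;C\mid B)+4$.

Given an *error scale* $e$, write $\xi\lesssim\xi'$ if $\mathbb E(\xi-\xi')^+=O(e)$. Write $\xi\approx\xi'$ if this holds in both directions. Variables are *nearly independent* (given $C$) if the sum of their entropies exceeds their joint entropy by $O(e)$ (all given $C$). By (P2), near independence gives approximate identities for $h$ as well as for $H$.

Our dependency systems come from sequences of explicit distributions, called *models*.

- The rules are all those that hold in every model.
- The *defect* $K$ of a law is the sum of $I(A;B\mid C)$ over all triples of coordinate sets for which this quantity is bounded along the models. The case $A=B$ covers conditional entropies.

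We name coordinates by their formulas in the models. In an arbitrary law these formulas are only names: no algebraic structure is assumed.

## 4. Geometrically decaying ranks

### 4.1. The models

A *module* is a finite $\mathbb F_2$-vector space with a nilpotent operator $\tau$. Let $d_j(M)=\dim\tau^jM-\dim\tau^{j+1}M$, the number of Jordan blocks longer than $j$. The next lemma is a form of the classical interlacing of invariant factors.

**Lemma 7.** Suppose that $|\dim M-\dim M'|\le C$ and $|d_j(M)-d_j(M')|\le C$ for all $j$, where $C$ is a positive integer. Then some linear map $\psi:M'\to M$ has kernel and cokernel of dimension $O(C)$, and $\operatorname{rank}(\psi\tau-\tau\psi)=O(C)$.

*Proof.* Let $\lambda_i,\lambda_i'$ be the block lengths in decreasing order, padded with zeros. Put $\mu_i=\min(\lambda_i,\lambda_i')$, so that $\lambda_{i+C}\le\mu_i\le\lambda_i$. Let $e_i$ generate the $i$th block of $M$.

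By triangularity, the vectors $\tau^{\lambda_i-\mu_i}e_i+e_{i+C}$ generate a submodule $M_0$ with block lengths $\mu_i$. The quotient is generated by $e_1,\dots,e_C$, so it has at most $C$ Jordan chains. Lift these chains, and concatenate them by redefining $\tau$ on their last vectors. This change has rank at most $C$ and turns $M$ into $M_0\oplus(\text{one block})$.

Do the same for $M'$. The two extra blocks have lengths differing by at most $C$, which gives $\psi$. ∎

Fix a Pisot number $\beta$: an algebraic integer greater than 1 whose other conjugates have modulus less than 1. We allow $\beta=2$. Let $p(z)=\sum_{i=0}^Dp_iz^i$ be its reversed minimal polynomial. Its only root in the closed unit disc is the simple root $1/\beta$.

For each $\nu$, choose a module $M$ of dimension $\nu$ with
$$d_j(M)=\nu(1-\beta^{-1})\beta^{-j}+O(1)\quad\text{for all }j.\tag{6}$$
For example, round down and add one block to make up the dimension.

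Fix $R\ge\sum|p_i|$, and let $\pi_r:M^R\to M$ be the projections. Using maps $\tau^i\pi_r$, with each $r$ used at most once in total, form surjections
$$U:M^R\to\bigoplus_{p_i>0}(\tau^iM)^{p_i},\qquad U':M^R\to\bigoplus_{p_i<0}(\tau^iM)^{-p_i}.$$
By (6), Lemma 7 applies to the two targets with bounded $C$. Put $W=U+\psi U'$.

A *form* is a tuple of maps chosen from $\tau^i\pi_r$ ($0\le i\le D$), $\pi_1+\pi_r$ ($r\ge2$) and $W$. In the model, $X,Y$ are independent and uniform in $M^R$. The coordinates are $*=(X,Y)$ and the values of all forms at
$$X,\qquad Y,\qquad X+Y,\qquad Y+\tau X,\qquad X+\tau Y.$$
In Section 5 the model will have more coordinates, including a tuple $Z$ independent of $(X,Y)$. For Theorem 2, $Z$ is empty.

### 4.2. The chain

Given any law, construct a Markov chain $G_1,G_2,\dots$ of samples from it. Obtain $G_{t+1}$ from $G_t$ by resampling conditionally on $(Z,Y)$ for odd $t$, and on $(Z,X)$ for even $t$.

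Let $X_0$ be the $X$ of $G_1$. Let $X_t$ be the $Y$ or $X$ retained between $G_t$ and $G_{t+1}$. Let $L_t$ be the coordinate of $G_t$ named $X_t+\tau X_{t-1}$. By the Markov property, each of $X_t$ and $L_t$ has mutual information at most $K$ with $(Z,X_0,\dots,X_{t-1})$.

**Lemma 8.** Put $\xi_j(\varphi)=h(\varphi(X_j)\mid L_{\le j})$. With error scale $(j+1)(K+1)$:

(a) $\xi_j(\varphi)\approx h(\varphi(X_j)\mid\varphi(L_{\le j}))$ for every form $\varphi$;

(b) $\xi_j(\tau^i\pi_r)\approx\beta^{-i-j}\xi_0(\pi_1)$.

*Proof.* (a) Let $\Phi=(\varphi(X_0),\dots,\varphi(X_j))$. Then $H(\varphi(L_{\le j})\mid\Phi)\approx0$, and
$$\begin{aligned}H(L_{\le j}\mid\Phi)&\ge H(X_1,\dots,X_j\mid\Phi,X_0)\approx\sum_{t=1}^jH(X_t\mid\varphi(X_t))\\&\ge\sum_{t=1}^jH(L_t\mid\varphi(L_t),X_{t-1})\approx\sum_{t=1}^jH(L_t\mid\varphi(L_t))\ge H(L_{\le j}\mid\varphi(L_{\le j})).\end{aligned}$$
Hence $I(L_{\le j};\Phi\mid\varphi(L_{\le j}))\approx0$, and (P2) gives (a).

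(b) Suppose $I(\varphi(X);\varphi'(X))$ is bounded in the models. Then the sequences $\Phi,\Phi'$ are nearly independent, so (a) gives
$$\xi_j(\varphi,\varphi')\approx\xi_j(\varphi)+\xi_j(\varphi').\tag{7}$$
The pairs $(\pi_1,\pi_1+\pi_r)$ and $(\pi_r,\pi_1+\pi_r)$ determine each other. So do $(U,W)$ and $(U',W)$, up to bounded entropy in the models. Equation (7) applies to all four pairs. Therefore
$$\xi_j(\pi_r)\approx\xi_j(\pi_1),\qquad\xi_j(U)\approx\xi_j(U').$$

Given $L_{j+1}$, the variables $\tau^i\pi_r(X_{j+1})$ and $\tau^{i+1}\pi_r(X_j)$ determine each other. Also $L_{j+1}$ is nearly independent of $X_{\le j}$. Hence $\xi_{j+1}(\tau^i\pi_r)\approx\xi_j(\tau^{i+1}\pi_r)$.

Writing $\xi_j=\xi_j(\pi_1)$, we obtain $\xi_j(\tau^i\pi_r)\approx\xi_{j+i}$. Expanding $U$ and $U'$ by (7) gives
$$\varepsilon_j:=\sum_ip_i\xi_{j+i}\approx0.$$
The coefficients of $(z-1/\beta)/p(z)=\sum_l\rho_lz^l$ decay exponentially. The sequence $(\xi_j)$ is bounded in $L^1$ by $H(*)$. So
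$$\xi_{j+1}-\xi_j/\beta=\sum_{l\ge0}\rho_l\,\varepsilon_{j+l}\approx0.$$
Summing with geometric weights gives $\xi_j\approx\beta^{-j}\xi_0$. ∎

### 4.3. Proof of Theorem 2

We may assume $\gamma>0$. Every real number field is generated by a Pisot number [S, Chapter I]. So we can choose $\beta$, $R$ and integers $u_i$ with $2R\gamma=\sum_{i<D}u_i\beta^{-i}$. Give every coordinate capacity 1.

The coordinate $X+Y$ forces $H(Y)=H(X)+O(K)$. Hence $H(*)=2R\,H(\pi_1X)+O(K+1)$. By Lemma 8 with $j=0$, every law satisfies
$$F_0:=\sum_iu_iH(\tau^i\pi_1X)=\gamma H(*)+O(K+1).$$
For a large integer $\Lambda$, the functional $F=F_0-\Lambda K$ is therefore at most $\gamma\log q+O(1)$.

The model with $\nu=\lfloor\log q/(2R)\rfloor$ is linear, so all its marginals are uniform. It has $K+\delta=O(1)$, and hence $F=\gamma\log q-O(1)$. Lemma 6 gives $\mathrm{ex}(q,\mathcal M)=\Theta(q^{T+\gamma})$ for some $\mathcal M$ and $T$. Now apply Theorem 3. ∎

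## 5. Proof of Theorem 1

The models now contain random subsets of $[N]$, whose intersection sizes fluctuate. A code within a constant factor of optimal would have to suppress these fluctuations. We show that they reappear, with probability bounded below, at arbitrarily many disjoint scales.

### 5.1. The system

Let $N$ be a power of 2, and take $\beta=2$ and $R=6$. Let $M$ have $(d_j)=(N,N/2,\dots,2,1,1,0,\dots)$. It has $N$ blocks and dimension $2N$, and it satisfies (6).

The Boolean ring $B=\mathbb F_2^N$ acts on $M$ block by block, commuting with $\tau$. Let $\iota:B\to\ker\tau$ be the natural $B$-linear bijection. Write $\bar f=1+f$.

Let $Z=(s,a,x,y,v,w)$ be uniform in $B^6$ and independent of $X,Y$. Now $*=(Z,X,Y)$, which has entropy $30N$. To the coordinates of Section 4 add
$$f_0(Z)\qquad\text{and}\qquad\iota f_0(Z)+\sum_{r=1}^6f_r(Z)\,\pi_r(\Xi).$$
Here $f_0,\dots,f_6$ range over all Boolean functions of six bits, applied entrywise, and $\Xi\in\{X,\,Y,\,Y+\tau X,\,X+\tau Y\}$. All these coordinates have capacity 120, and $K$ is defined using them.

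Call a set $A$ of these coordinates *regular* if its entropy in every model is $r(A)N$, with $4r(A)$ a fixed integer. For each regular $A$, require that it take at most $q^{4r(A)}$ values, each with at most $q^{120-4r(A)}$ extensions to $*$. Two extra coordinates per set enforce this.

Apply Lemma 6 with $F=-K$ to obtain $\mathcal M$ and $T$. Part (a) gives $\mathrm{ex}(q,\mathcal M)\le q^T$.

**Lower bound.** Fix a model with parameter $N_0$. Take the uniform distribution on sequences of $\ell$ outcomes in which every outcome appears equally often. By symmetry, all marginals are uniform.

By the standard bounds for type classes, a set $A$ takes at most $2^{\ell H(A)}$ values, each with at most $2^{\ell H(*\mid A)}$ extensions. Its entropy is $\ell H(A)-O_{N_0}(\log\ell)$. So this is a law at size $q=2^{\ell N_0/4}$, and $K+\delta=O(\ell)=O(\log q/N_0)$ for large $\ell$. Lemma 6(b) and monotonicity in $q$ give $\mathrm{ex}(q,\mathcal M)=q^{T-o(1)}$.

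By Theorem 3, it remains to prove that $\mathrm{ex}(q,\mathcal M)=o(q^T)$.

### 5.2. Flat laws and test functions

Suppose not. Then for arbitrarily large $q$ there are laws with $K+\delta=O(1)$. From now on put $N=4\log q$.

By (P1) and Markov's inequality, at least half the mass lies on words of probability $O(2^{-30N})$. Keep only these words. Then repeatedly delete all words sharing a value of a regular set $A$ whose remaining mass is below $c_02^{-r(A)N}$. For a small constant $c_0$, mass at least $1/4$ survives.

Condition on what survives. Each conditional mutual information $I$ becomes at most $4(I+1)$. So still $K=O(1)$, and the law is now *flat*:
$$\text{every occurring value of a regular set }A\text{ has probability }\Theta(2^{-r(A)N}).\tag{8}$$

Complementing entries of $Z$ permutes the coordinates and preserves the models. Each of these 64 *relabellings* takes our law to another flat law with the same defect.

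Let $b$ be one of the 70 balanced Boolean functions of $(a,x,y)$. Consider a triple $(s',b',v')$ of values of the coordinates $s,b,v$, such that the pairs $(s',v')$ and $(b',v')$ both occur. The rules then determine the symbols $s'v'$ and $b'v'$. Define
$$g_b(s',b',v')=\log\#\{v'':(s',v'')\text{ and }(b',v'')\text{ occur},\ s'v''=s'v',\ b'v''=b'v'\},$$
and put $\theta_b=N/4-g_b$. In the model, $\theta_b$ is the weight of $s'\vee b'$ minus $3N/4$.

**Proposition 9.** There is a constant $c_*>0$ such that, for each fixed $\varepsilon\in(0,1)$ and all large $N$, some relabelling and some $b$ give at least $c_*2^{3N}$ triples with
$$N^{\varepsilon/4}\le\theta_b\le N^{2\varepsilon}.$$

There are at most $64\cdot70$ test functions, each defined on $O(2^{3N})$ triples. The intervals for $\varepsilon=10^{-1},10^{-2},\dots$ are disjoint. So Proposition 9 gives a contradiction, and proves Theorem 1.

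To prove it, fix $\varepsilon$ and choose an even $j$ with $m:=N2^{-j}\in[N^\varepsilon,4N^\varepsilon]$. Run the chain $G_1,\dots,G_j$. The error scale is now $\log N$. No implied constant depends on $\varepsilon$.

### 5.3. Conditioning down to scale $m$

Let $\kappa$ be a possibly empty tuple of linearly independent $\mathbb F_2$-combinations of the entries of $Z$. A *$\kappa$-form* is an expression $\varphi=\sum_rf_r(\kappa)\pi_r$, which we name by its value at $Z$. Define its *history* and its *label* by
$$\mathbf H_\varphi=\big(\varphi(Z),\varphi(X_0),\dots,\varphi(X_j)\big),\qquad c_\varphi=\big(\varphi(L_{\le j}),\ \varphi(X_j)+\iota\varphi(Z)\big).$$
The label is a function of the history. Put $c=(c_s,c_a,c_x,c_y,c_v,c_w)$. In the model, $c$ reveals $Z$ outside a fixed set of $m$ positions.

Call $\varphi_1,\dots,\varphi_l$ *independent over $\kappa$* if, for each value of the bits of $\kappa$, their nonzero coefficient vectors together with those of $\kappa$ are linearly independent in $\mathbb F_2^6$.

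**(A)** *In this case the histories $\mathbf H_\kappa,\mathbf H_{\varphi_1},\dots,\mathbf H_{\varphi_l}$ are nearly independent given $\kappa$. The values $\varphi_i(Z)$ are nearly independent given $(\kappa,c)$.*

Extend the list so that, with $\kappa$, it always spans $\mathbb F_2^6$. In the model, the values of these forms at $Z$ are independent given $\kappa$. So are their values at $Y$, and these are jointly independent of $(Z,X)$ given $\kappa$. The same holds with $X,Y$ exchanged. The chain rule gives the first assertion, with error $O(1)$ per step.

Given $\kappa$, the label $c$ is equivalent to $(c_\kappa,c_{\varphi_1},\dots,c_{\varphi_l})$. Conditioning on a separate function of each history preserves near independence. This gives the second assertion.

**(B)** *For each entry $Z_r$ of $Z$, we have $h(Z_r\mid c_{Z_r})\approx m$.*

Put $X'=\pi_r(X_j)$ and $V=X'+\iota Z_r$. Given $V$, the variables $Z_r$ and $X'$ determine each other. Also $V$ determines $\tau X'$, and given $\tau X'$ it is nearly independent of $X_{\le j}$. Thus
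$$h(Z_r\mid c_{Z_r})\approx h(X'\mid\pi_r(L_{\le j}),\tau X')\approx\xi_j(\pi_r)-\xi_j(\tau\pi_r)\approx m.$$
Here we used Lemma 8 and $\xi_0(\pi_1)=2N+O(1)$, which follows from (8).

Let $\alpha$ range over the 16 point indicators on the bits of $(s,a,x,y)$. The forms $\alpha v$ are independent over $(s,a,x,y)$. By (A) and (B), one of them satisfies
$$H(\alpha v\mid s,a,x,y,c,\bar\alpha v)\gtrsim m/16.\tag{9}$$
Relabel so that $\alpha=\bar sa\bar x\bar y$.

### 5.4. A small perturbation of $s$

Put $u=s+a$ and $\eta=(u,\bar us)$. Take a conditionally independent copy of the whole chain given
$$(\eta,\ c_s,\ \mathbf H_x,\mathbf H_y,\mathbf H_v,\mathbf H_w),$$
and let $\tilde s$ be its value of $s$. Symbols such as $\tilde sv$ refer to coordinates of this copy.

By (A), the six basic histories are nearly independent. This has the following consequence.

**(C)** *Given $(\eta,c_s)$, the variable $\tilde s$ is nearly independent of the original chain. In particular, $(\mathbf H_s,\mathbf H_a,\tilde s)$ is nearly independent of $(\mathbf H_x,\mathbf H_y,\mathbf H_v,\mathbf H_w)$.*

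By symmetry between the two copies, we may put
$$d=H(sv\mid s,\tilde s,\tilde sv)=H(\tilde sv\mid s,\tilde s,sv).$$

**Lemma 10.** We have $h(\tilde sv\mid s,\tilde s,sv)\lesssim m$ and $d\gtrsim m/48$.

*Proof of the upper bound.* Consider the $v$-form $p=w+vs$, and let $\tilde p$ be its value in the copy. The chain-rule argument of (A) shows that $\mathbf H_p$ is nearly independent of $(v,\mathbf H_s)$, since $w$ is a uniform mask in the model.

Given $(v,\mathbf H_s)$, the value, label and history of $p$ are equivalent to those of $w$. So $h(p\mid c_p)\approx m$ by (B). Also, by (C), $\mathbf H_p$ is nearly independent of $(s,\tilde s,v)$.

The label $c_p$ is a function of $(v,c_s,c_w)$, so it is the same in both copies. Finally, $sv$ and $p$ determine $w$, and then $\tilde p$ determines $\tilde sv$. Therefore
$$h(\tilde sv\mid s,\tilde s,sv)\approx h(\tilde sv\mid s,\tilde s,sv,\mathbf H_p)\lesssim h(\tilde p\mid c_p)\approx m.$$

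*Proof of the lower bound.* Put $z=u(s+\bar x\bar y)$, so that $z\bar s=\alpha$. The forms $\bar us,\ u(s+\bar yx),\ x,\ v$ are independent over $(u,y)$, and $z=u(s+\bar yx)+u\bar y$. Also $u,x,y,v$ are nearly independent given $c$. So (A) gives
$$I(\eta,z;x,v\mid y,c)\approx0.$$
Symmetrically, $I(\eta,z;y\mid x,c)\approx0$. Since $I(x;y\mid c)\approx0$, it follows that $I(\eta,z;x,y,v\mid c)\approx0$.

Put $Q=(c,\eta,z,\tilde s)$. By (C), $I(Q;x,y,v\mid c)\approx0$. So any three linearly independent combinations of $x,y,v$ are nearly independent given $Q$.

For such a combination $\xi$, put $\langle\xi\rangle=(\bar z\xi,\tilde s\xi)$, a function of $(Q,\xi)$. Any two of $\langle\xi\rangle,\langle\xi'\rangle,\langle\xi+\xi'\rangle$ determine the third.

Let $V=(Q,\langle x\rangle,\langle y\rangle)$, so that $I(x;y\mid V)\approx0$. Apply the Shannon inequality $H(E)\le H(E\mid x)+H(E\mid y)+I(x;y)$, conditionally on $V$, to the product coordinate $E=xy$:
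$$H(xy\mid x+y,V)\lesssim H(xy\mid x,V)+H(xy\mid y,V).\tag{10}$$

Let $(\kappa,\xi,f)$ be one of $(x,y,x)$, $(y,x,y)$ and $(x+y,\,x,\,1+x+y)$. In each case $f$ is a function of $\kappa$, and $xy=f\xi$. Put $S=(c,s,a,x,y,\tilde s)$. Then
$$\begin{aligned}H(xy\mid\kappa,V)&\approx H(f\xi\mid\kappa,Q,\langle\xi\rangle,\xi+v)=H(fv\mid\kappa,Q,\langle v\rangle,\xi+v)\\&\approx H(fv\mid\kappa,Q,\langle v\rangle)\approx H(fv\mid S,\bar zv,\tilde sv).\end{aligned}$$
The last step uses $I(v;S\mid c)\approx0$.

Given $S$, the pair $(\bar zv,sv)$ is equivalent to $\bar\alpha v$. For $f=x$ or $f=y$ we have $f\alpha=0$, so the last entropy is at most $d$. For $f=1+x+y$ we have $f\alpha=\alpha$, so it is at least
$$H(\alpha v\mid S,\bar\alpha v)-d\gtrsim m/16-d,$$
by (9) and (C). Now (10) gives $3d\gtrsim m/16$. ∎

### 5.5. A large deviation of the test function

Keep the law of $\omega=(s,\tilde s,v)$ fixed. A *good coupling* is a joint law of $\omega$ and $(a,x,y)$ such that $(s,a,x,y,v)$ has its original law and $H(v\mid s,\tilde s,a,x,y)\approx N$. The coupling constructed above is good, by (A) and (C).

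Resampling $(a,x,y)$ from its original law given $(s,v,b)$ preserves goodness, because $I(a,x,y;s,v)=O(1)$. So does resampling it given only $(s,v)$. Call this last coupling $\mu_0$.

From now on, $g_b$ and $\theta_b$ are evaluated at $(\tilde s,b,v)$. Consider any distribution on which $g_b$ is defined, and any variable $S$ that determines $(\tilde s,b)$. Then
$$0\le\mathbb Eg_b-H(v\mid S,\tilde sv,bv)\le N-H(v\mid S)+O(1).\tag{11}$$
The first inequality is the support bound. The second is Jensen's inequality: given $S$, the fibre sizes $2^{g_b}$ sum to $O(2^N)$.

**An upper bound.** In a good coupling take $S=(s,\tilde s,b)$. Then $h(v\mid S)\approx N$ by (P1). By (8), given $S$ the pair $(sv,bv)$ takes $O(2^{3N/4})$ values. So (P1), (P2) and Lemma 10 give
$$N/4\lesssim h(v\mid S,sv,bv)\lesssim h(\tilde sv\mid s,\tilde s,sv)+g_b\lesssim m+g_b.$$
That is,
$$\theta_b\lesssim m\quad\text{in every good coupling.}\tag{12}$$

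**A lower bound.** In the original coupling, take $b=\bar a$, $S=(s,\tilde s,a)$ and $o=s\vee a$. The coordinates $sav$ and $ov$ are functions of $(\eta,v)$, so both copies share them. Hence, given $S$:

- $ov$ determines $sv$ and $\tilde sv$;
- $\tilde sv$ determines $sav$, so $(\tilde sv,\bar av)$ determines $sv$ and $\bar ov$.

It follows that
$$H(\bar av\mid S,\tilde sv)\ge H(sv\mid S,\tilde sv)+H(\bar ov\mid S,ov)\approx d+N/4.$$
Since $H(v\mid\tilde s,\tilde sv)=N/2+O(1)$, inequality (11) gives $\mathbb E\theta_{\bar a}\gtrsim d$.

Put $D_b=I(b;\tilde s\mid s,v)$. Then $D_{\bar a}\le I(a;c_s\mid s,v)+H(\tilde s\mid c_s)$. So, by (A), (B) and Lemma 10,
$$\mathbb E\theta_{\bar a}\gtrsim m/48,\qquad D_{\bar a}\lesssim m.\tag{13}$$

**Children.** Given a balanced $b$, list the points of $\{0,1\}^3$ where $b=1$ as $P_1,\dots,P_4$, and the other points as $P_1',\dots,P_4'$. Let the *child* $b_l$ be the indicator of $\{P_i:i\ne l\}\cup\{P_l'\}$. The children are balanced, any three of them are independent in the model, and $\sum_lb_l=1+2b$ as real functions.

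Put $\Delta_b=2\theta_b-\sum_l\theta_{b_l}$ and $S=(\tilde s,a,x,y)$. Given $S$, the coordinate $bv$ is equivalent to the tuple $(\mathbf 1_Pv)_{b(P)=1}$, and likewise for the children. Submodularity therefore gives
$$\sum_lH(b_lv\mid S,\tilde sv)\ge H(v\mid S,\tilde sv)+2H(bv\mid S,\tilde sv).$$
Equivalently,
$$\sum_lH(v\mid S,\tilde sv,b_lv)\le H(v\mid S,\tilde sv)+2H(v\mid S,\tilde sv,bv).$$
By (8), given $(\tilde s,\tilde sv)$ the variable $v$ takes $O(2^{N/2})$ values. With (11) we obtain
$$\mathbb E\Delta_b\le4\big(N-H(v\mid S)\big)+O(1).\tag{14}$$
This holds for every distribution in which $(\tilde s,v)$ and $(a,x,y,v)$ take only occurring values.

Start from a good coupling and resample $(a,x,y)$ given $(s,v,b)$. By (14), the average of $\mathbb E\theta_{b_l}$ over $l$ is $\gtrsim\mathbb E\theta_b/2$. Any three children are independent given $(s,v)$ up to error $O(1)$, so their values $D_{b_l}$ sum to at most $D_b+O(1)$. Thus the average of $D_{b_l}$ is at most $D_b/3+O(1)$.

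Do this 25 times, starting from (13), and average over all choices of children. Some good coupling $\mu$ and some $b$ then satisfy
$$\mathbb E_\mu\theta_b/60-D_b\gtrsim c_1m,\qquad c_1=2^{-25}/2880-3^{-25}>0.\tag{15}$$

### 5.6. From a large deviation to a likely one

Define
$$\Phi_\omega(\lambda)=\max_b\log\mathbb E_{\mu_0}\big[2^{\lambda\theta_b^+}\bigm|\omega\big].$$
For $\mu$ and $b$ as in (15), the Gibbs variational inequality gives
$$\Phi_\omega(1/60)\ge\Psi(\omega):=\mathbb E_\mu[\theta_b\mid\omega]/60-\mathrm{KL}\big(\mu(b\mid\omega)\,\|\,\mu_0(b\mid\omega)\big).$$
The divergence has mean $D_b$. So $\mathbb E\Psi\gtrsim c_1m$ by (15), while $\Psi\lesssim m$ by (12). For large $N$, therefore,
$$\Phi_\omega(1/60)\ge c_1m/2\tag{16}$$
with probability at least $c_1/3$.

Under $\mu_0$, each value of $(\tilde s,a,x,y,v)$ has probability $O(2^{-5N})$, and $(\tilde s,a,x,y)$ takes $O(2^{4N})$ values. If the event $\Delta_b\ge r$ has probability $p$, then (14), applied conditionally on this event, gives $r\le4\log(1/p)+O(1)$. Hence $\mathbb E_{\mu_0}2^{\Delta_b^+/5}=O(1)$.

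By Markov's inequality, with probability at least $c_1/4$ the value $\omega$ satisfies both (16) and
$$\mathbb E_{\mu_0}\big[2^{\Delta_b^+/5}\bigm|\omega\big]=O(1)\quad\text{for all }b.$$
Fix such an $\omega$, and work under $\mu_0$ given $\omega$.

By (8), the joint law of any three children is at most a constant times the product of their marginals. Hölder's inequality over the four triples of children gives, for $f_l\ge0$,
$$\mathbb E\prod_lf_l(b_l)\le O(1)\prod_l\big(\mathbb Ef_l(b_l)^{4/3}\big)^{3/4}.\tag{17}$$
We have $\theta_b^+\le\frac12\big(\Delta_b^++\sum_l\theta_{b_l}^+\big)$. Use Hölder's inequality with exponents $21$ and $21/20$ to separate $\Delta_b^+$, and then apply (17). Since $\frac12\cdot\frac{21}{20}\cdot\frac43=0.7$, there is a constant $C\ge1$ such that
$$\Phi_\omega(\lambda)\le3\Phi_\omega(0.7\lambda)+C\qquad(0<\lambda\le1/60).\tag{18}$$

Put $\lambda_i=0.7^i/60$, and take the first $i$ with $\Phi_\omega(\lambda_i)\le10C$. By (16) and (18), $11C\cdot3^i\ge c_1m/2$. Since $10/7>3^{0.32}$, for large $N$ we have $i\ge1$ and
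$$1/\lambda_i\ge m^{0.3}\ge N^{\varepsilon/4}.$$
Minimality of $i$ and (18) also give $\Phi_\omega(\lambda_i)>3$ and $\Phi_\omega(\lambda_{i-1})\le31C$.

So for some $b$, the variable $\zeta=2^{\lambda_i\theta_b^+}$ has $\mathbb E\zeta\ge8$ and $\mathbb E\zeta^{10/7}\le2^{31C}$. Hölder's inequality bounds $\Pr(\zeta\ge2)$ below by a positive constant. On this event $\theta_b\ge1/\lambda_i\ge N^{\varepsilon/4}$.

Averaging over $\omega$, some $b$ has $\mu_0(\theta_b\ge N^{\varepsilon/4})$ bounded below by a positive constant independent of $\varepsilon$. By (12), $\mu_0(\theta_b>N^{2\varepsilon})=o(1)$. Finally, by (8), each triple $(\tilde s,b,v)$ has $\mu_0$-probability $O(2^{-3N})$. This proves Proposition 9, and with it Theorem 1. ∎
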